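\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\sdepth}{\operatorname{sdepth}}
\newcommand{\pt}[1]{\widetilde{#1}}
\newcommand{\PP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Pointed complexes \\ and the conjectures of Garsia and Stanley}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  We introduce pointed versions of simplicial complexes and of posets,
  analogous to pointed partitions, and determine their links,
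  $h$-polynomials and homology. They provide a Cohen--Macaulay poset
  with $32$ elements whose order complex is not partitionable, and a
  squarefree monomial ideal with a linear resolution whose Stanley
  depth is smaller than its depth. This disproves Garsia's conjecture,
  and Stanley's depth conjecture for ideals. The difference between
  depth and Stanley depth turns out to be unbounded, both for ideals
  and for their quotients.
\end{abstract}

\section*{Introduction}

A pure shellable complex is Cohen--Macaulay, and it is also
partitionable: its faces can be split into intervals, one for each
facet. R.~Stanley \cite{St79} conjectured that the first of these
properties already implies the second, and A.~Garsia \cite{Ga} made
the same conjecture for order complexes of posets. Stanley later
proposed an algebraic generalization \cite{St82}: every finitely
generated $\ZZ^n$-graded module $M$ over a polynomial ring $S$ in $n$
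variables should satisfy $\sdepth M\geq\depth M$, where $\sdepth$ is
now called the Stanley depth. The two main cases are $M=S/I$ and
$M=I$, for a monomial ideal $I$.

A.~Duval, B.~Goeckner, C.~Klivans and J.~Martin \cite{DGKM} found a
Cohen--Macaulay complex which is not partitionable, and so disproved
the inequality for quotients $S/I$. A balanced example was then given
by M.~Juhnke-Kubitzke and L.~Venturello \cite{JV}. These complexes are
not order complexes, and they do not decide the case of ideals.
L.~Katth\"an \cite{Ka} conjectured that the Betti poset of $I$
determines the Stanley projective dimensions of $I$ and $S/I$, and
showed that this would imply
\begin{equation}
  \label{weak}
  \sdepth I\geq\depth I
  \quad\text{and}\quad
  \sdepth S/I\geq\depth S/I-1 .
\end{equation}
To our knowledge, Garsia's conjecture and both inequalities
(\ref{weak}) have remained open. We show here that all three are
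false.

\medskip

The poset that we construct has $32$ elements and $150$ maximal
chains. Its order complex is of dimension $3$, is Cohen--Macaulay over
$\ZZ$ and over every field, and is not partitionable
(Theorem~\ref{garsia}). The ideal that we construct lives in $116$
variables and is generated by squarefree monomials of degree $112$.
Over every field it has a linear resolution of length $2$, so its
depth is $114$, while its Stanley depth is at most $113$
(Theorem~\ref{stanley}). By taking joins, we make
$\depth M-\sdepth M$ arbitrarily large, both when $M$ is a
Cohen--Macaulay quotient by quadratic monomials and when $M$ is a
monomial ideal with a linear resolution (Corollaries~\ref{gapquotient}
and~\ref{gapideal}). All the verifications are done by hand.

\medskip

The construction resembles the work of F.~Chapoton and
B.~Vallette \cite{CV} on pointed partitions. They enlarge the
partition lattice by choosing an element in each block, and they
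compare two partitions only when these choices are compatible. The
intervals of the enlarged poset stay within the same family, and its
invariants are computed by summing over subsets of pointed indices. Our
construction is similar, for an arbitrary complex or poset, except that the
blocks are now auxiliary sets, each carried by some of the vertices.
Links stay within the family, and the $h$-polynomial and the homology
split into sums over subsets of blocks.

With a single block, pointing amounts to gluing many copies of a
complex along an induced subcomplex. This gluing, and the pigeonhole
argument which isolates one copy, are due to \cite{DGKM}. Pointing
with two blocks iterates the operation, and isolates the complement of
a \emph{union} of induced subcomplexes. This extra freedom is what
allows us to stay among posets in one example, and to keep the
$h$-polynomial of degree $2$ in the other. Five of the eight facets
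used in the second example are those of the small relative complex
exhibited in \cite{DGKM}. When every block is carried by a single
vertex, pointing is the inflation of A.~Bj\"orner, M.~Wachs and
V.~Welker \cite{BWW}.

\subsection*{Conventions}

Posets and simplicial complexes are finite. The empty set is a face of
every complex, except for the void complex, which has no faces.
Homology is reduced, with coefficients in $\ZZ$ or in a field. A
complex $\Delta$ of dimension $d$ is \emph{Cohen--Macaulay} if
$H_i(\lk_\Delta\sigma)=0$ for every face $\sigma$ and every
$i<d-|\sigma|$. Its \emph{$h$-polynomial} is
\begin{equation}
  h_\Delta(t)=\sum_{\sigma\in\Delta}t^{|\sigma|}(1-t)^{d+1-|\sigma|}.
\end{equation}
A complex of dimension $d$ is \emph{constructible} if it is a simplex,
or the union of two constructible complexes of dimension $d$ whose
intersection is constructible of dimension $d-1$. Pure shellable
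complexes are constructible, and so are cones over constructible
complexes. Constructible complexes are Cohen--Macaulay over $\ZZ$ and
over every field (\emph{cf.} \cite[\S11]{Bj}).

An \emph{interval partition} of $\Delta$ is a partition of its set of
faces into intervals
$[R,G]=\{\sigma : R\subseteq\sigma\subseteq G\}$. We call $R$ the
\emph{bottom} and $G$ the \emph{top} of the interval. A pure complex
is \emph{partitionable} if it has an interval partition in which every
top is a facet.

Let $\kk$ be a field and $S=\kk[X_1,\dots,X_n]$. A \emph{Stanley
decomposition} of a $\ZZ^n$-graded $S$-module $M$ is a finite
decomposition of vector spaces $M=\bigoplus_i m_i\kk[Z_i]$, where
$m_i$ is homogeneous, $Z_i$ is a set of variables and $m_i\kk[Z_i]$ is
free over $\kk[Z_i]$. The \emph{Stanley depth} $\sdepth M$ is the
largest possible value of $\min_i|Z_i|$.

For a complex $\Delta$ with $n$ vertices, let $\kk[\Delta]$ be its
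Stanley--Reisner ring, and let $I(\Delta)\subseteq S$ be the ideal
generated by the monomials $\prod_{v\notin F}X_v$, where $F$ runs over
the facets. We use the following three results.

\begin{enumerate}
\item[(A)] If $\Delta$ is Cohen--Macaulay of dimension $d$ over $\kk$,
  then $\kk[\Delta]$ is a Cohen--Macaulay ring of depth $d+1$
  \cite{Re}.
\item[(B)] Under the same hypothesis, $I(\Delta)$ has a linear
  resolution, whose Betti numbers satisfy
  $\sum_i\beta_i t^i=h_\Delta(1+t)$ \cite{ER}. By the
  Auslander--Buchsbaum formula, $\depth I(\Delta)=n-\deg h_\Delta$.
\item[(C)] For squarefree monomial ideals $I\subsetneq J\subseteq S$,
  consider the partitions into intervals of the set of supports of the
  squarefree monomials in $J\setminus I$. Then $\sdepth J/I$ is the
  maximum, over these partitions, of the smallest size of a top
  \cite{HVZ}.
\end{enumerate}
The supports of the squarefree monomials of $I(\Delta)$ are the
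complements of the faces of $\Delta$. So (C) gives
\begin{equation}
  \label{sdepth}
  \sdepth\kk[\Delta]=\max_{\PP}\min_{[R,G]\in\PP}|G|,
  \qquad
  \sdepth I(\Delta)=n-\min_{\PP}\max_{[R,G]\in\PP}|R|,
\end{equation}
where $\PP$ runs over the interval partitions of $\Delta$.

\section{Pointed complexes}

This section sets up the general construction. The two examples are
treated in Sections~\ref{secposet} and~\ref{secideal}.

\subsection{Definitions}

\subsubsection{Complexes}

Let $\Delta$ be a simplicial complex with vertex set $V$. Fix subsets
$V_1,\dots,V_m$ of $V$ and non-empty finite sets $B_1,\dots,B_m$,
called \emph{blocks}. The vertices in $V_j$ are said to \emph{carry}
the block $B_j$. For a face $\sigma$, put
$s(\sigma)=\{j : \sigma\cap V_j\neq\emptyset\}$.

\begin{definition}[Pointed face]
  A \emph{pointed face} is a pair $(\sigma,b)$ with $\sigma\in\Delta$
  and $b\in\prod_{j\in s(\sigma)}B_j$. We set
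  $(\tau,b')\leq(\sigma,b)$ if $\tau\subseteq\sigma$ and $b'$ is the
  restriction of $b$ to $s(\tau)$.
\end{definition}

The pointed faces below $(\sigma,b)$ correspond to the subsets of
$\sigma$, and a pointed face is determined by the pointed vertices
below it. Hence the pointed faces form a simplicial complex
$\pt{\Delta}$, of the same dimension as $\Delta$.

Each $b\in B_1\times\dots\times B_m$ defines, by restriction, an
embedding of $\Delta$ in $\pt\Delta$. Its image is the \emph{copy} of
$\Delta$ indexed by $b$. A face $(\sigma,b)$ is \emph{full} if
$s(\sigma)=\{1,\dots,m\}$. A full face lies in exactly one copy, and
every face containing it lies in that same copy.

Let $\Delta_j$ be the subcomplex induced on $V\setminus V_j$. For
$J\subseteq\{1,\dots,m\}$, put
\begin{equation}
  \Delta_J=\bigcup_{j\in J}\Delta_j,
  \qquad
  n_J=\prod_{j\in J}(|B_j|-1),
\end{equation}
so that $\Delta_\emptyset$ is void and $n_\emptyset=1$. A face
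$\sigma$ lies outside $\Delta_J$ exactly when $J\subseteq s(\sigma)$.

The class of pointed complexes is stable under taking links.

\begin{proposition}
  \label{links}
  The link of $(\sigma,b)$ in $\pt\Delta$ is isomorphic to the pointed
  complex built on $\lk_\Delta\sigma$ with the blocks $B_j$, for
  $j\notin s(\sigma)$.
\end{proposition}

\begin{proof}
  This link consists of the $(\tau,b')$ such that
  $\tau\in\lk_\Delta\sigma$ and $b'$ agrees with $b$ on
  $s(\sigma)\cap s(\tau)$. Forgetting the coordinates in $s(\sigma)$
  gives the isomorphism.
\end{proof}

\subsubsection{Posets}
\label{posets}

Suppose that $\Delta$ is the order complex of a poset $P$, and that
each $V_j$ is \emph{convex}: if $p\leq q\leq r$ and $p,r\in V_j$, then
$q\in V_j$. Write $s(p)$ for $s(\{p\})$.

\begin{definition}[Pointed poset]
  The poset $\pt P$ consists of the pairs $(p,b)$ with $p\in P$ and
  $b\in\prod_{j\in s(p)}B_j$. We set $(p,b)\leq(q,b')$ if $p\leq q$
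  and $b$ agrees with $b'$ on $s(p)\cap s(q)$.
\end{definition}

This relation is transitive, since $p\leq q\leq r$ implies
$s(p)\cap s(r)\subseteq s(q)$. A chain of $\pt P$ is a chain of $P$
together with one element in each block that this chain carries.
Therefore the order complex of $\pt P$ is $\pt\Delta$.

\subsection{$h$-polynomials}

\begin{proposition}
  \label{hpoly}
  Suppose that $\Delta$ has dimension $d$, and that $\Delta_J$ has
  dimension $d-1$ for every $J\neq\emptyset$. Then
  \begin{equation}
    h_{\pt\Delta}(t)=|B_1|\cdots|B_m|\,h_\Delta(t)
    -(1-t)\sum_{J\neq\emptyset}n_J\,h_{\Delta_J}(t).
  \end{equation}
\end{proposition}

\begin{proof}
  The number of pointed faces over $\sigma$ is
  $\prod_{j\in s(\sigma)}|B_j|=\sum_{J\subseteq s(\sigma)}n_J$. So
  \begin{equation}
    h_{\pt\Delta}(t)=\sum_J n_J\sum_{\sigma\in\Delta\setminus\Delta_J}
    t^{|\sigma|}(1-t)^{d+1-|\sigma|}.
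  \end{equation}
  The inner sum is $h_\Delta$ for $J=\emptyset$, and
  $h_\Delta-(1-t)h_{\Delta_J}$ otherwise. Finally
  $\sum_J n_J=|B_1|\cdots|B_m|$.
\end{proof}

\subsection{Homology}

The same sum over subsets of blocks appears at the level of chain
complexes.

\begin{theorem}
  \label{homology}
  For every $i$, there is an isomorphism
  \begin{equation}
    H_i(\pt\Delta)\cong\bigoplus_{J\subseteq\{1,\dots,m\}}
    H_i(\Delta,\Delta_J)^{\oplus n_J}.
  \end{equation}
\end{theorem}

\begin{proof}
  Orient each pointed face like the face under it. Let $E_j$ be the
  free module on $B_j$. The augmented chain complex of $\pt\Delta$ is
  the direct sum, over $\sigma\in\Delta$, of the modules
  $\sigma\otimes\bigotimes_{j\in s(\sigma)}E_j$. When the differential
  removes a vertex, it applies the augmentation of $E_j$ for every $j$
  which disappears from $s(\sigma)$.

  Choose $o_j\in B_j$, and split $E_j$ into the span of $o_j$ and the
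  kernel $W_j$ of the augmentation, which is free of rank $|B_j|-1$.
  Expand the tensor products, and collect the terms in which $W_j$
  occurs exactly for $j\in J$. These terms are indexed by the faces
  with $J\subseteq s(\sigma)$. They form a subcomplex, in which a
  boundary term vanishes as soon as an element of $J$ disappears from
  $s(\sigma)$. This subcomplex is the relative chain complex of
  $(\Delta,\Delta_J)$, tensored with $\bigotimes_{j\in J}W_j$.
\end{proof}

\begin{corollary}
  \label{CM}
  If $\Delta$ is Cohen--Macaulay of dimension $d$, and $\Delta_J$ is
  Cohen--Macaulay of dimension $d-1$ for every $J\neq\emptyset$, then
  $\pt\Delta$ is Cohen--Macaulay.
\end{corollary}

\begin{proof}
  By Proposition~\ref{links} and Theorem~\ref{homology}, the $i$-th
  homology of the link of $(\sigma,b)$ is a sum of copies of
  $H_i(\lk_\Delta\sigma,\lk_{\Delta_J}\sigma)$, for sets $J$ disjoint
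  from $s(\sigma)$. Let $i<d-|\sigma|$. Then $H_i(\lk_\Delta\sigma)$
  and $H_{i-1}(\lk_{\Delta_J}\sigma)$ both vanish, and the long exact
  sequence of the pair shows that the relative group vanishes too.
\end{proof}

\subsection{Interval partitions of joins}

Let $\Delta^{*k}$ be the join of $k$ disjoint copies of $\Delta$. Its
face poset is the $k$-th Cartesian power of that of $\Delta$, so its
intervals are products $L_1\times\dots\times L_k$ of intervals of
$\Delta$. Its $h$-polynomial is $h_\Delta^k$, and it is
Cohen--Macaulay when $\Delta$ is.

\begin{lemma}
  \label{average}
  Let $\mathcal{S}$ be a non-empty set of faces of $\Delta$, and let
  $f$ be a real function on the intervals of $\Delta$. Suppose that,
  for every interval partition of $\Delta$, the mean over
  $\sigma\in\mathcal{S}$ of the value of $f$ on the interval
  containing $\sigma$ is at least $\lambda$. Then every interval
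  partition of $\Delta^{*k}$ has a member $L_1\times\dots\times L_k$
  with $f(L_1)+\dots+f(L_k)\geq k\lambda$.
\end{lemma}

\begin{proof}
  For $\mathbf{s}=(\sigma_1,\dots,\sigma_k)\in\mathcal{S}^k$, let
  $\prod_l L_l(\mathbf{s})$ be the member containing $\mathbf{s}$. Fix
  $l$ and all the $\sigma_r$ with $r\neq l$. The faces of
  $\Delta^{*k}$ with these fixed coordinates form a copy of the face
  poset of $\Delta$. The given partition cuts out an interval
  partition of this copy, in which $\sigma_l$ lies in
  $L_l(\mathbf{s})$. Hence the mean of $f(L_l(\mathbf{s}))$ over
  $\mathcal{S}^k$ is at least $\lambda$. Summing over $l$, the mean of
  $\sum_l f(L_l(\mathbf{s}))$ is at least $k\lambda$, so some
  $\mathbf{s}$ reaches this value.
\end{proof}

\section{A pointed poset and Garsia's conjecture}
\label{secposet}

\subsection{Definition}

Let $P$ be the poset with fourteen elements, arranged in four levels
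\[
  \{a_0,a_1,a_2\},\quad \{c_0,c_1,c_2,c_3\},\quad
  \{e_0,e_1,e_2,e_3\},\quad \{x_0,x_1,x_2\},
\]
whose cover relations are the following:
\begin{equation}
  \begin{array}{l@{\qquad}l@{\qquad}l}
    c_0>a_0,     & e_0>c_1,c_2,     & x_0>e_0,e_1,\\
    c_1>a_0,a_1, & e_1>c_0,c_1,c_2, & x_1>e_1,e_2,e_3,\\
    c_2>a_1,a_2, & e_2>c_0,c_1,c_3, & x_2>e_2.\\
    c_3>a_1,     & e_3>c_2,c_3,     &
  \end{array}
\end{equation}
Its order complex $\Delta$ is pure of dimension $3$, with $25$ facets.
The elements $c_0$ and $e_0$ are incomparable. We take $m=2$ and
\begin{equation}
  V_1=\{a_0,a_1,a_2,c_1,c_2,e_0\},
  \qquad
  V_2=\{x_0,x_1,x_2,e_1,e_2,c_0\}.
\end{equation}
The involution $a_k\leftrightarrow x_k$, $c_k\leftrightarrow e_k$
reverses the order and exchanges $V_1$ with $V_2$. We refer to it as
the \emph{duality} of $P$. The only elements lying strictly between
two elements of $V_1$ are $c_1$ and $c_2$. So $V_1$ is convex, and so
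is $V_2$ by duality.

Let $|B_1|=2$ and $|B_2|=3$. The pointed poset $\pt P$ of
Section~\ref{posets} then has $6\cdot2+6\cdot3+2=32$ elements. Every
maximal chain of $P$ carries both blocks, so $\pt P$ has
$6\cdot 25=150$ maximal chains.

\subsection{Homology}

\begin{theorem}
  \label{posetCM}
  The order complex $\pt\Delta$ of $\pt P$ is Cohen--Macaulay of
  dimension $3$, over $\ZZ$ and over every field.
\end{theorem}

\begin{proof}
  Apply Corollary~\ref{CM}, whose hypotheses are checked in
  Lemma~\ref{basePoset}.
\end{proof}

\begin{lemma}
  \label{basePoset}
  The complex $\Delta$ is constructible of dimension $3$. The
  complexes $\Delta_1$, $\Delta_2$ and $\Delta_1\cup\Delta_2$ are
  constructible of dimension $2$.
\end{lemma}

\begin{proof}
  For $p\in P$, let $D(p)$ and $C(p)$ be the order complexes of
  $\{q : q<p\}$ and $\{q : q\leq p\}$. Thus $C(p)$ is a cone over
  $D(p)$. The four complexes $D(e_k)$ are paths, with successive
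  vertices as follows:
  \[
    \begin{array}{l@{\qquad}l}
      D(e_0):\ a_0,c_1,a_1,c_2,a_2; &
      D(e_1):\ c_0,a_0,c_1,a_1,c_2,a_2;\\
      D(e_2):\ c_0,a_0,c_1,a_1,c_3; &
      D(e_3):\ c_3,a_1,c_2,a_2.
    \end{array}
  \]
  Hence each $C(e_k)$ is constructible of dimension $2$. The same
  holds for the three complexes $D(x_k)$.
  \begin{enumerate}
  \item $D(x_2)=C(e_2)$.
  \item $D(x_0)=C(e_1)\cup C(e_0)$, and the two pieces meet in the
    path $D(e_0)$.
  \item $D(x_1)=C(e_1)\cup C(e_2)\cup C(e_3)$. The first two pieces
    meet in the path $c_0,a_0,c_1,a_1$, and the third meets their
    union in the path $D(e_3)$.
  \end{enumerate}
  Now $\Delta=C(x_1)\cup C(x_0)\cup C(x_2)$. The first two pieces meet
  in $C(e_1)$, and the third meets their union in $C(e_2)$. So
  $\Delta$ is constructible.

  The facets of $\Delta_1$ are
  \[
    c_0e_1x_0,\quad c_0e_1x_1,\quad c_0e_2x_1,\quad c_0e_2x_2,\quad
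    c_3e_2x_1,\quad c_3e_2x_2,\quad c_3e_3x_1 .
  \]
  This order is a shelling: the minimal new faces are successively
  $\emptyset$, $x_1$, $e_2$, $x_2$, $c_3$, $c_3x_2$ and $e_3$. By
  duality $\Delta_2$ is shellable too. Finally $\Delta_1\cap\Delta_2$
  is the edge $c_3e_3$, so $\Delta_1\cup\Delta_2$ is constructible.
\end{proof}

\subsection{Interval partitions}

\begin{theorem}
  \label{garsia}
  The order complex of the Cohen--Macaulay poset $\pt P$ is not
  partitionable.
\end{theorem}

We prove a more precise statement. Call \emph{special} the nine edges
\[
  \{p,x_0\}\ \text{ for } p\in\{a_2,c_2,a_1,c_1,a_0\},
  \qquad
  \{a_0,q\}\ \text{ for } q\in\{x_2,e_2,x_1,e_1,x_0\}
\]
of $\Delta$. The edge $\{a_0,x_0\}$ occurs in both lists. Each special
edge meets both $V_1$ and $V_2$, so it gives one full edge in each of
the six copies of $\Delta$. We call these $54$ edges of $\pt\Delta$
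special as well.

\begin{proposition}
  \label{special}
  In every interval partition of $\pt\Delta$, some special edge lies
  in an interval whose top is not a facet.
\end{proposition}

\begin{proof}
  For a face $\tau$, let $T(\tau)$ be the top of the interval
  containing $\tau$. For $j\in B_2$, the face $T(\{(x_0,j)\})$ points
  at most one element of $B_1$. For $i\in B_1$, the face
  $T(\{(a_0,i)\})$ points at most one element of $B_2$. Since
  $2\cdot3>2+3$, there is a pair $(i,j)\in B_1\times B_2$ such that
  \begin{equation}
    \label{goodpair}
    T(\{(x_0,j)\}) \text{ does not point } i,
    \qquad
    T(\{(a_0,i)\}) \text{ does not point } j.
  \end{equation}
  Identify $\Delta$ with its copy indexed by $(i,j)$, and suppose that
  $T(\tau)$ is a facet for each of its nine special edges $\tau$.
  These edges are full, so all these facets lie in the same copy.

  We first claim that the five edges $\{p,x_0\}$, for
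  $p\in\{a_2,c_2,a_1,c_1,a_0\}$, lie in five different intervals. If
  two of them were in one interval, their intersection $\{x_0\}$ would
  be in it too. Then $T(\{x_0\})$ would contain a vertex $p\in V_1$
  pointed by $i$, contrary to (\ref{goodpair}).

  The elements of the two lowest levels which lie below $x_0$ form the
  path
  \[
    a_2-c_2-a_1-c_1-a_0-c_0 .
  \]
  The facet $T(\{p,x_0\})$ contains exactly one edge $\epsilon(p)$ of
  this path, and $p\in\epsilon(p)$. The triangle
  $\epsilon(p)\cup\{x_0\}$ lies between $\{p,x_0\}$ and this facet, so
  it is in the same interval as $\{p,x_0\}$. By the claim, the five
  edges $\epsilon(p)$ are distinct. Starting from the end $a_2$, we
  find successively
  \[
    \epsilon(a_2)=a_2c_2,\quad \epsilon(c_2)=c_2a_1,\quad
    \epsilon(a_1)=a_1c_1,\quad \epsilon(c_1)=c_1a_0,\quad
    \epsilon(a_0)=a_0c_0 .
  \]
  In particular $T(\{a_0,x_0\})$ contains $c_0$.

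  The dual argument uses the second half of (\ref{goodpair}), the five
  edges $\{a_0,q\}$ and the path $x_2-e_2-x_1-e_1-x_0-e_0$. It shows
  that $T(\{a_0,x_0\})$ contains $e_0$. This is impossible, because
  $T(\{a_0,x_0\})$ is a chain and $c_0$, $e_0$ are incomparable.
\end{proof}

Theorem~\ref{garsia} follows. The same proposition also refutes the
second inequality in (\ref{weak}).

\begin{corollary}
  \label{gapquotient}
  For every $k\geq1$, the ring $\kk[\pt\Delta^{*k}]$ is a
  Cohen--Macaulay quotient of a polynomial ring by squarefree
  quadratic monomials, and
  \begin{equation}
    \depth\kk[\pt\Delta^{*k}]-\sdepth\kk[\pt\Delta^{*k}]\geq k/54 .
  \end{equation}
\end{corollary}

\begin{proof}
  The complex $\pt\Delta^{*k}$ is the order complex of the ordinal sum
  of $k$ copies of $\pt P$, so its minimal non-faces have two
  elements. By (A), the ring is Cohen--Macaulay of depth $4k$. Apply
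  Lemma~\ref{average} to the set of special edges and to
  $f([R,G])=4-|G|$. By Proposition~\ref{special}, we may take
  $\lambda=1/54$. So every interval partition of $\pt\Delta^{*k}$ has
  a top of size at most $4k-k/54$, and (\ref{sdepth}) gives the
  result.
\end{proof}

\begin{remark}
  Taking all faces as the set $\mathcal{S}$, the same argument gives
  an unbounded gap for the joins of any non-partitionable
  Cohen--Macaulay complex, for instance that of \cite{DGKM}.
\end{remark}

\section{A pointed complex and Stanley's conjecture for ideals}
\label{secideal}

By (B) and (\ref{sdepth}), it is enough to find a Cohen--Macaulay
complex with an $h$-polynomial of degree $2$, in which every interval
partition has a bottom with at least three vertices.

\subsection{Definition}

Let $\Sigma$ be the complex on the vertices
$u_0,u_1,u_2,v_0,v_1,v_2,w,w'$ with the eight facets
\begin{equation}
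  \begin{array}{l@{\qquad}l}
    F_0=u_0u_1v_0v_1, & F_4=u_1v_1ww',\\
    F_1=u_0u_1v_1v_2, & F_1'=u_1u_2v_0v_1,\\
    F_2=u_0v_0v_1v_2, & F_2'=u_0u_1u_2v_0,\\
    F_3=u_1v_1v_2w,   & F_3'=u_1u_2v_1w.
  \end{array}
\end{equation}
The five facets which avoid $w$ are those coming from \cite{DGKM}. The
involution $u_k\leftrightarrow v_k$ fixes $F_0$ and $F_4$, and
exchanges $F_l$ with $F_l'$ for $l=1,2,3$. We take $m=2$ and
\begin{equation}
  V_1=\{u_0,u_1,u_2\},\qquad V_2=\{v_0,v_1,v_2\},\qquad
  |B_1|=|B_2|=N\geq 1 .
\end{equation}
The pointed complex $\pt\Sigma$ has $n=6N+2$ vertices. It has $8N^2$
facets, all of which are full.

\subsection{$h$-polynomial and homology}

\begin{theorem}
  \label{complexCM}
  The complex $\pt\Sigma$ is Cohen--Macaulay of dimension $3$, over
  $\ZZ$ and over every field, and
  \begin{equation}
    h_{\pt\Sigma}(t)=1+(6N-2)\,t+(8N^2-6N+1)\,t^2 .
  \end{equation}
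\end{theorem}

\begin{proof}
  The order $F_0,F_1,F_2,F_1',F_2',F_3,F_3',F_4$ is a shelling of
  $\Sigma$, with minimal new faces
  \[
    \emptyset,\quad v_2,\quad v_0v_2,\quad u_2,\quad u_0u_2,\quad
    w,\quad u_2w,\quad w' .
  \]
  Hence $h_\Sigma=1+4t+3t^2$. The facets of $\Sigma_1\cup\Sigma_2$ are
  \[
    v_0v_1v_2,\quad v_1v_2w,\quad v_1ww',\quad
    u_1ww',\quad u_1u_2w,\quad u_0u_1u_2 .
  \]
  The first three are those of $\Sigma_1$, and the last three those of
  $\Sigma_2$. Each triangle after the first shares an edge with the
  preceding one and has one new vertex. So the three complexes are
  shellable of dimension $2$, with
  $h_{\Sigma_1}=h_{\Sigma_2}=1+2t$ and
  $h_{\Sigma_1\cup\Sigma_2}=1+5t$.

  Corollary~\ref{CM} shows that $\pt\Sigma$ is Cohen--Macaulay. By
  Proposition~\ref{hpoly}, its $h$-polynomial is
  \[
    N^2(1+4t+3t^2)-(1-t)\bigl(2(N-1)(1+2t)+(N-1)^2(1+5t)\bigr),
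  \]
  which expands to the stated formula.
\end{proof}

\subsection{Interval partitions}

\begin{theorem}
  \label{stanley}
  Let $N\geq19$ and $n=6N+2$. Over every field, the ideal
  $I(\pt\Sigma)$ in $n$ variables is generated by $8N^2$ squarefree
  monomials of degree $n-4$, has a linear resolution, and satisfies
  \begin{equation}
    \sdepth I(\pt\Sigma)\leq n-3<n-2=\depth I(\pt\Sigma).
  \end{equation}
\end{theorem}

\begin{proof}
  The linear resolution and the depth are given by
  Theorem~\ref{complexCM} and (B). Fix an interval partition of
  $\pt\Sigma$. Each facet $F$ is the top of an interval $[R(F),F]$,
  and the bottoms $R(F)$ are pairwise distinct.

  We count the faces with at most two vertices which are not full.
  They are the empty face, the $6N+2$ vertices, and the edges lying
  over $\Sigma_1\cup\Sigma_2$. The latter complex has six edges
  carrying $B_1$ only, six carrying $B_2$ only, and the edge $ww'$. So
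  there are $12N+1$ such edges, and $18N+4$ such faces in all.

  Each of these faces is the bottom of at most one facet, and each
  facet lies in exactly one of the $N^2$ copies of $\Sigma$. Hence, in
  at least $N^2-18N-4$ copies, every facet $F$ with $|R(F)|\leq2$ has
  a full edge as its bottom. By Lemma~\ref{packing} below, each of
  these copies has a facet with $|R(F)|\geq3$. Therefore
  \begin{equation}
    \label{count}
    \#\{F : |R(F)|\geq3\}\geq N^2-18N-4 .
  \end{equation}
  The right-hand side is positive for $N\geq19$, and (\ref{sdepth})
  gives the bound on the Stanley depth.
\end{proof}

\begin{lemma}
  \label{packing}
  It is impossible to choose, in each facet $F$ of $\Sigma$, an edge
  $R(F)$ of the form $u_kv_l$ so that the intervals $[R(F),F]$ are
  pairwise disjoint.
\end{lemma}

\begin{proof}
  Suppose that such a choice exists. The chosen edges are distinct.
  The only available edge in $F_4$ is $u_1v_1$. Those in $F_3$ are
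  $u_1v_1$ and $u_1v_2$, so $R(F_3)=u_1v_2$. It follows that $R(F_1)$
  is $u_0v_1$ or $u_0v_2$. In both cases the triangle $u_0v_1v_2$
  belongs to $[R(F_1),F_1]$.

  This triangle is also contained in $F_2$, so $R(F_2)$ is neither
  $u_0v_1$ nor $u_0v_2$. Hence $R(F_2)=u_0v_0$. The same reasoning,
  applied to $F_4,F_3',F_1',F_2'$, gives $R(F_2')=u_0v_0$. This is a
  contradiction.
\end{proof}

The value $N=19$ gives the ideal in $116$ variables mentioned in the
introduction. A slightly larger value gives an unbounded gap.

\begin{corollary}
  \label{gapideal}
  Let $N=25$. For every $k\geq1$, the squarefree monomial ideal
  $I_k=I(\pt\Sigma^{*k})$ has a linear resolution, and
  \begin{equation}
    \depth I_k-\sdepth I_k\geq\frac{17\,k}{5000}.
  \end{equation}
\end{corollary}

\begin{proof}
  The complex $\pt\Sigma^{*k}$ is Cohen--Macaulay, has $kn$ vertices,
  and has an $h$-polynomial of degree $2k$. By (B), the resolution is
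  linear and $\depth I_k=kn-2k$.

  In an interval partition of $\pt\Sigma$, at most $n$ facets have
  $|R(F)|=1$, and at most one has $R(F)=\emptyset$. With
  (\ref{count}), this gives
  \[
    \sum_F\bigl(|R(F)|-2\bigr)\geq(N^2-18N-4)-(n+2)=N^2-24N-8=17 ,
  \]
  where the sum runs over the $5000$ facets. Apply Lemma~\ref{average}
  to the set of facets, with $f([R,G])=|R|$ and $\lambda=2+17/5000$.
  Every interval partition of $\pt\Sigma^{*k}$ then has a bottom of
  size at least $2k+17k/5000$, and (\ref{sdepth}) gives the result.
\end{proof}

\begin{remark}
  Both $\pt\Delta$ and $\pt\Sigma$ are in fact constructible. Pointing
  with $B_1$ alone glues copies of $\Delta$ along $\Delta_1$, and
  copies of $\Delta_2$ along the edge $\Delta_1\cap\Delta_2$. The
  results are constructible, of dimensions $3$ and $2$. Pointing with
  $B_2$ then glues copies of the first along the second. The argument
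  for $\Sigma$ is identical.
\end{remark}

\begin{remark}
  Our examples have dimension $3$, and we have not decided whether a
  Cohen--Macaulay complex of dimension $2$ is always partitionable.
  Nor have we decided Garsia's conjecture for lattices: in $\pt P$,
  pointed copies of $c_0$ and $c_1$ can have several minimal upper
  bounds.
\end{remark}

\end{document}
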